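# On representations of Artin groups arising from Temperley–Lieb relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Coxeter graph with no bond labelled $3$. We study the quotient of the group algebra of the Artin group $A(X)$ by the relations that define the generalized Temperley–Lieb algebra, with the quadratic Hecke relation left out. We show that the finite dimensional modules for this quotient separate the elements of $A(X)$, and more generally the cosets of any parabolic subgroup. It follows that $A(X)$ is residually finite and that its parabolic subgroups are separable. In particular, every even Artin group is residually finite.

## Introduction

Our aim is to show that the Temperley–Lieb relations retain enough information to prove residual finiteness for a large class of Artin groups.

The generalized Temperley–Lieb algebra $TL(X)$ of Graham [10] is obtained from the group algebra of the Artin group $A(X)$ by imposing a quadratic relation for each vertex and one further relation for each finite bond. Green [11] embedded $TL(X)$, in types $A$, $B$, $H$ and $I$, in planar algebras whose strings carry labels from a Verlinde algebra. Since the work of Jones [15], a basic question about such algebras has been how much of the Artin group survives in their representations.

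We keep the bond relations and discard the quadratic ones, and we call the resulting algebra $\widetilde{TL}(X)$. At a bond labelled $m$, the Verlinde algebra supplies only finitely many characters. When $m\ge4$, we replace these by continuous families of dihedral representations, which can be glued together along an arbitrary graph. Our main result (Theorem 3.2.1 and Corollary 3.3.1) is the following.

**Theorem.** *Let $X$ be a finite Coxeter graph with no bond labelled $3$, let $A_I$ be a standard parabolic subgroup of $A(X)$, and let $g\notin A_I$. Then some finite dimensional $\widetilde{TL}(X)$-module contains a vector that is fixed by $A_I$ but not by $g$. Consequently $A(X)$ embeds in the unit group of $\widetilde{TL}(X)$, it is residually finite, and its parabolic subgroups are separable.*

There is no restriction on the rank, or on which pairs of generators commute.

Residual finiteness of Artin groups is a long-standing problem. It follows from linearity in spherical type [3, 7, 9, 16] and in the right-angled case [13]. It is also known for even Artin groups of FC type [6], for certain amalgams [5], and for many groups of rank three [14]. As far as we know, it was open for even Artin groups in general. The word problem for the groups considered here was solved in [4]; we do not use that work.

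Several of our tools are old. The generators act by block triangular matrices, as in the Burau representation and in Katz's middle convolution [8]. Arguments with leading coefficients in transcendental parameters go back to Shalen [18], and Humphries [13] used generic Burau matrices for right-angled groups. We close up a partial construction in the manner of M. Hall [12]. The new ingredients are the dihedral representations of §2 and the way they are fitted to a given word in §3.

Our modules depend on the element $g$, so we do not prove that $A(X)$ is linear. Nor do we prove that $A(X)$ embeds in $TL(X)$ itself.

## 1. Blocks and networks

In §1, we define $\widetilde{TL}(X)$ and explain how to build modules for it from rank two data.

### 1.1 Artin groups and Temperley–Lieb relations

Let $X$ be a Coxeter graph with finite vertex set $S$ and labels $m(s,t)$. If $3\le m(s,t)\le\infty$, we call $\{s,t\}$ a *bond* and say that $s$ and $t$ are *adjacent*. We call $X$ *3-free* if no label equals $3$.

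The Artin group $A(X)$ has generators $\sigma_s$ for $s\in S$, subject to the braid relations. For $I\subseteq S$, we write $A_I$ for the subgroup generated by the $\sigma_s$ with $s\in I$. An element $x$ of the Coxeter group lifts, through any reduced expression, to an element $\sigma_x\in A(X)$.

**Definition 1.1.1.** The algebra $\widetilde{TL}(X)$ is the quotient of $\mathbb CA(X)$ by the ideal generated by the elements
$$\sum_{x\in\langle s,t\rangle}(-1)^{\ell(x)}\sigma_x,$$
where $\{s,t\}$ runs over the bonds with finite label.

If we put $T_s=-\sigma_s$ and also impose $(T_s-q)(T_s+1)=0$, we recover $TL(X)$ with parameter $q$, as in [11, Definition 4.1.1].

**Definition 1.1.2.** A *letter* of *type* $s$ is a power $\sigma_s^k$ with $k\ne0$. A *word* is a product $x_L\cdots x_2x_1$ of letters. Because groups act on the left, we call $x_1$ the *first* letter, and we use "before" and "earliest" accordingly. A word is *minimal* if no word with fewer letters represents the same element.

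Let $G_m$ be the Artin group of a single bond labelled $m$, with generators $\sigma$ and $\tau$ of types $s$ and $t$.

**Lemma 1.1.3 (Appel–Schupp [1, Lemma 6]).** *A nonempty word in which consecutive letters have different types, and which represents the identity of $G_m$, has at least $2m$ letters.* ∎

### 1.2 Blocks

**Definition 1.2.1.** An *$m$-block* consists of finite dimensional complex vector spaces $U_s$ and $U_t$ with chosen bases, together with operators $\sigma,\tau$ on $U=U_s\oplus U_t$. The basis vectors are called *nodes*, of types $s$ and $t$ respectively. We require the following.

- (B1) $(\sigma-1)U\subseteq U_s$ and $(\tau-1)U\subseteq U_t$.
- (B2) Each node of type $s$ (respectively, $t$) is an eigenvector of $\sigma$ (respectively, $\tau$) with a transcendental eigenvalue.
- (B3) For all $w_s\in U_s$ and $w_t\in U_t$, the affine maps $v\mapsto\sigma v+w_s$ and $v\mapsto\tau v+w_t$ satisfy the braid relation of length $m$. This is vacuous if $m=\infty$.

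Let $\pi_s,\pi_t$ be the two projections, and let $v\in U$. The *value* of a node is its coordinate in $v$. The *input* to a node of type $s$ is its coordinate in $(\sigma-1)\pi_tv$, and symmetrically for type $t$. Thus $\sigma$ changes the value $p$ of a node of type $s$ and eigenvalue $\lambda$ to $\lambda p$ plus its input.

We write $(k)_\lambda=(\lambda^k-1)/(\lambda-1)$, or simply $(k)$. This is nonzero if $k\neq0$ and $\lambda$ is transcendental.

**Lemma 1.2.2.** *Suppose that $\sigma,\tau$ satisfy (B1).*

(i) *If they satisfy the braid relation and $\sigma\tau-1$ is invertible, then the affine maps in (B3) have a common fixed point, and (B3) holds.*

(ii) *The hypotheses of (i) hold if $\sigma=YJ$ and $\tau=JY$, where $J^2=1$ and $Y^m$ is a scalar $z$ with $z^2\ne0,1$.*

*Proof.* (i) By (B1), the kernel of $(\sigma-1)+(\tau-1)$ consists of vectors fixed by both $\sigma$ and $\tau$, so it is zero. The preimage of $-w_s-w_t$ under this map is the required fixed point. Translation by it conjugates the affine maps to $\sigma$ and $\tau$.

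(ii) We have $\sigma\tau=Y^2$, and both sides of the braid relation equal $zJ^m$. ∎

**Example 1.2.3.** Let $\lambda=-\beta^2$ be transcendental.

(i) If $m$ is even or infinite, a single node of type $s$ and eigenvalue $\lambda$ forms a block, with $\tau=1$. We call it *trivial*.

(ii) Let $m$ be finite and let $c=2\cos(j\pi/m)$ with $0<j<m/2$. The *Chebyshev block* has one node of each type, and
$$\sigma=\begin{pmatrix}\lambda&\beta c\\0&1\end{pmatrix},\qquad \tau=\begin{pmatrix}1&0\\ \beta c&\lambda\end{pmatrix}.$$
Lemma 1.2.2 applies with $J$ exchanging the nodes, because $Y=\sigma J$ has the distinct eigenvalues $\beta e^{\pm ij\pi/m}$.

(iii) Let $m\ge5$ be odd, and take the direct sum of the Chebyshev blocks with $j=1$ and $j=2$. The scalar $c$ becomes a $2\times2$ matrix $C$, and $C^2$ has distinct eigenvalues. We may therefore change basis, in the same way in $U_s$ and $U_t$, so that $(C^2)_{11}=0$. We call this a *double block*, and we call its first node of type $s$ the *root*. Suppose that the root has value $p$ and the other nodes have value zero. After applying $\tau^k$, the input to the root is $(k)\beta^2(C^2)_{11}p=0$.

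**Remark 1.2.4.** The numbers $c$ in (ii) define characters of the Verlinde algebra $V_{m-1}$. With $\beta=-v$, the Chebyshev blocks are the modules obtained from the diagrams of [11, Theorem 4.2.4 (iv)] by evaluating the label on the propagating edge at $c$.

### 1.3 Networks

**Definition 1.3.1.** A *network* on $X$ consists of

- a finite set of nodes, each with a type in $S$ and a transcendental eigenvalue;
- a distinguished node $z_1$;
- for each bond $\{s,t\}$, a partition of the nodes of types $s$ and $t$ into $m(s,t)$-blocks having these eigenvalues.

Let $V$ have a basis consisting of the nodes and one further vector $\xi$. The *total input* to a node is the sum of its inputs from all the blocks containing it, plus the coefficient of $\xi$ if the node is $z_1$. We let $\sigma_s$ change the value $p$ of each node of type $s$ and eigenvalue $\lambda$ to $\lambda p+w$, where $w$ is its total input, and leave all other coordinates alone.

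Note that $\sigma_s^k$ changes $p$ to $\lambda^kp+(k)_\lambda w$, and that $\sigma_s$ fixes $\xi$ unless $s$ is the type of $z_1$.

**Proposition 1.3.2.** *These operators make $V$ into a $\widetilde{TL}(X)$-module.*

*Proof.* The operators are invertible, and they commute for non-adjacent types. If $\{s,t\}$ is a bond, the inputs that come from $\xi$ and from the other bonds are unaffected by $\sigma_s$ and $\sigma_t$. The braid relation therefore follows from (B3).

Let $m(s,t)$ be finite, and let $V_s$ be the span of the nodes of type $s$. Evaluating the relation (B3) at $v=0$ with $w_t=0$ shows that $V_s$ is annihilated by
$$F=\sum_{x\in\langle s,t\rangle,\ xs>x}(-1)^{\ell(x)}\sigma_x .$$
The element in Definition 1.1.1 equals $F(1-\sigma_s)$, and $(1-\sigma_s)V\subseteq V_s$. ∎

## 2. The dihedral case

In §2, we show that a suitable block can carry a nonzero signal through a given dihedral word to a new node of either type.

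### 2.1 Statement and notation

**Definition 2.1.1.** A word $a$ in $G_m$ is *admissible* if it is minimal, it has at least two letters, and every minimal word for the same element has first letter of type $t$.

**Proposition 2.1.2.** *Let $4\le m\le\infty$ and let $a$ be admissible in $G_m$. Let $\lambda$ be transcendental, let $p,w\in\mathbb C$ be nonzero, and choose one of the types $s,t$. Then there is an $m$-block, with a node $e$ of type $s$ and eigenvalue $\lambda$ and a node $e'\neq e$ of the chosen type, with the following property. If $G_m$ acts by the affine maps*
$$\sigma\cdot v=\sigma v+we,\qquad \tau\cdot v=\tau v,$$
*then in the vector $a\cdot(pe)$, the node $e'$ has nonzero value and nonzero input. If $m$ is odd, each eigenvalue occurs equally often among the nodes of the two types.*

An admissible word in $G_\infty$ is admissible in $G_m$ for all large $m$, by Lemma 1.1.3, and any $m$-block is an $\infty$-block. We therefore assume that $m$ is finite.

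Put $y=\sigma\tau$ and $p_j=\lambda^jp+(j)w$, so that $p_{j+1}=\lambda p_j+w$. At most one $p_j$ vanishes. If $p_j=0$, let $H=\sigma^{-j}\langle\tau\rangle\sigma^j$; if no $p_j$ vanishes, let $H=1$. Since $p_j=w$ is equivalent to $p_{j-1}=0$, we have
$$p_j=0\ \Rightarrow\ y\sigma^j\in\sigma^{j+1}H,\qquad p_j=w\ \Rightarrow\ y^{-1}\sigma^j\in\sigma^{j-1}H.\tag{1}$$

**Lemma 2.1.3.** *We have $a\notin\langle\tau\rangle\langle\sigma\rangle H$.*

*Proof.* Since $p_0\ne0$, an element of this set is either a power of $\tau$, or is given by an alternating word with at most four letters whose first letter has type $s$. If $a$ were such an element, admissibility would force $a$ to have two or three letters. Comparing the two words would give a nontrivial relation with at most seven letters, contrary to Lemma 1.1.3. ∎

In all the blocks used below, $y-1$ is invertible. For a Laurent polynomial $f$, we write
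$$[f]=(y-1)^{-1}f(y)e .$$
The common fixed point $o$ of the two affine maps satisfies $yo=o-we$, so $o=-[w]$. It follows that $\tau[1]=[1]$ and $\sigma[1]=[y]$. Since $e=[y-1]$ and $\sigma e=\lambda e$, we obtain
$$\sigma[\alpha+\beta y]=[-\lambda\beta+(\alpha+(\lambda+1)\beta)y]\qquad(\alpha,\beta\in\mathbb C).\tag{2}$$
Put $\xi_j=p_je-o=[w-p_j+p_jy]$. Then $\sigma\xi_j=\xi_{j+1}$, the group $H$ fixes $\xi_0$, and
$$\gamma\cdot(pe)=\gamma\xi_0-[w]\qquad(\gamma\in G_m).\tag{3}$$

### 2.2 The case $m=4$

Let $z\neq 0,1$. On a space with basis $e,e^*$, put
$$\sigma=\begin{pmatrix}\lambda&\lambda^2/z-1\\0&1\end{pmatrix},\qquad\tau=\begin{pmatrix}1&0\\-z/\lambda&-z/\lambda\end{pmatrix}.$$
Then $y^2=z$ and $y^{-1}e=\lambda^{-1}(e-e^*)$. By Lemma 1.2.2 (i), this is a $4$-block whenever $z/\lambda$ is transcendental.

Because $y^2$ is a scalar, (2) applies to each pair $(f_{2i},f_{2i+1})$ of coefficients of a Laurent polynomial $f$. The operator $\sigma^k$ preserves the sum of each pair, and it acts by
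$$(\alpha,0)\mapsto(\alpha-(k)\alpha,\ (k)\alpha),\qquad(0,\beta)\mapsto(-\lambda(k)\beta,\ \beta+\lambda(k)\beta).\tag{4}$$
For $\gamma\in G_4$, we thus have $\gamma\xi_0=[f]$, where $f$ is independent of $z$ and $f(1)=w$.

Let $\Sigma_i=\sum_{l\le i}f_l$. By (3), $\gamma\cdot(pe)=\sum_iv_iy^ie$, where $v_i=w-\Sigma_i$ for $i\ge0$ and $v_i=-\Sigma_i$ for $i<0$. Hence $\gamma\cdot(pe)=P_\gamma(z)e+Q_\gamma(z)e^*$, where
$$P_\gamma=\sum_i(v_{2i}+\lambda^{-1}v_{2i-1})z^i,\qquad Q_\gamma=-\lambda^{-1}\sum_iv_{2i-1}z^i .$$

**Lemma 2.2.1.** *The Laurent polynomial $Q_a$ is nonzero, and $P_a$ is not constant.*

*Proof.* Suppose that (a) $Q_a=0$, or that (b) $P_a$ is constant. Let $K=\langle\sigma\rangle$ in case (a) and $K=\langle\tau\rangle$ in case (b). The assumption then holds for every element of $KaH$. Choose
$$\gamma=y^{2n}\sigma^{k_r}y\cdots\sigma^{k_1}y\,\sigma^j\in KaH$$
with $r\ge0$ minimal. Put $\Theta_i=\lambda\Sigma_{2i}+\Sigma_{2i-1}$. The two cases say:

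- (a) $\Sigma_i=0$ for odd $i<0$, and $\Sigma_i=w$ for odd $i>0$;
- (b) $\Theta_i=0$ for $i<0$, and $\Theta_i=(\lambda+1)w$ for $i>0$.

Suppose that $r\ge1$. Minimality gives $k_1,\dots,k_{r-1}\ne0$, and by (1) it gives $p_j\ne0,w$. In case (b) it also gives $k_r\ne-1,0$, because $\sigma^{-1}y=\tau$ and $y=y^2\tau^{-1}\sigma^{-1}$.

Write $\sigma^{-k_r}\gamma\xi_0=[f']$ and $N=n+r$. By (4) and induction on $r$, the lowest term of $f'$ is $\beta y^{2n+1}$ and the highest is $\alpha y^{2N}$, for some nonzero $\alpha,\beta$. Applying $\sigma^{k_r}$, we find
$$\Sigma_{2n+1}=\beta,\qquad\Sigma_{2N-1}=w-\alpha,$$
$$\Theta_n=-\lambda^2(k_r)\beta,\qquad\Theta_N=(\lambda+1)w-(k_r+1)_\lambda\,\alpha .$$
In either case this forces $n\ge0$ and $N\le0$, which is absurd.

Hence $\gamma=y^{2n}\sigma^j$. In case (a), the equalities $\Sigma_{2n-1}=0$ and $\Sigma_{2n+1}=w$ force $n=0$.

In case (b), we have $\Theta_i=0$ for $i<n$, $\Theta_n=\lambda(w-p_j)$, and $\Theta_i=(\lambda+1)w$ for $i>n$. There are three possibilities:

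- $n=0$;
- $n=1$ and $p_{j+1}=0$, in which case $\gamma=\tau\sigma\tau\sigma^{j+1}$;
- $n=-1$ and $p_{j-1}=0$, in which case $\gamma=\tau^{-1}\sigma^{-1}\tau^{-1}\sigma^{j-1}$.

In every case $a\in\langle\tau\rangle\langle\sigma\rangle H$, contrary to Lemma 2.1.3. ∎

*Proof of Proposition 2.1.2 for $m=4$.* For type $t$, take $e'=e^*$ and a generic $z$. The value of $e'$ is $Q_a(z)$, and its input is $-(z/\lambda)P_a(z)$.

For type $s$, take the direct sum of two such blocks with generic parameters $z'$ and $z''$. If $e^{(1)},e^{(2)}$ are their nodes of type $s$, use the new basis $e=e^{(1)}+e^{(2)}$, $e'=e^{(1)}$. The value of $e'$ is $P_a(z')-P_a(z'')$. Its input is the corresponding difference for $(\lambda^2/z-1)Q_a(z)$. This last Laurent polynomial is nonzero and vanishes at $z=\lambda^2$, so it is not constant. ∎

### 2.3 A family of blocks for $m\ge5$

Let $\Bbbk\subset\mathbb C$ be the field generated by $\lambda$, $p$, $w$ and the algebraic numbers. Let $\eta$ be transcendental over $\Bbbk$, and let $\zeta=e^{2\pi i/m}$. Put
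$$U_0=\mathbb C[Y]\Big/\prod_{i=0}^4(Y-\eta\zeta^i),\qquad U=U_0\oplus\mathbb Cv_0,\qquad Yv_0=\eta v_0,$$
and let $e=1\in U_0$. Then $Y^m=\eta^m$, and $U$ has the basis $Y^{-2}e,\dots,Y^2e,v_0$.

Let $\varphi$ be the coordinate of $Y^2e$ in this basis, and put
$$\psi=\varphi\circ(Y-Y^{-1}),\qquad e_1=(Y-\lambda Y^{-1})e,\qquad u=e+\lambda\eta^{-1}Y^{-1}e+v_0 .$$
Note that $(Y-\eta)u=e_1+(\lambda/\eta-\eta)e$. Until the end of §2, the symbol $\equiv$ denotes congruence modulo $m$.

**Lemma 2.3.1.**

(i) *We have $\varphi(Y^ke)=\eta^{k-2}R_k$, where $R_k$ is algebraic, and $R_k=0$ if and only if $k\equiv-2,-1,0$ or $1$.*

(ii) *We have $\varphi(Y^ku)=0$ if and only if $k\equiv-1,0$ or $1$.*

(iii) *We have $\psi(Y^ku)=0$ if and only if $k\equiv0$.*

*Proof.* The function $k\mapsto\varphi(Y^ke)$ is a linear combination of the functions $(\eta\zeta^i)^k$ for $0\le i\le4$. It therefore equals $\eta^{k-2}R(\zeta^k)$ for a polynomial $R$ of degree at most $4$. This polynomial vanishes at $\zeta^{-2},\zeta^{-1},1,\zeta$ and takes the value $1$ at $\zeta^2$, which proves (i). The other parts follow from the transcendence of $\eta$ and $\lambda$, and the formulae
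$$\varphi(Y^ku)=\eta^{k-2}R_k+\lambda\eta^{k-4}R_{k-1},$$
$$\psi(Y^ku)=\eta^{k-1}R_{k+1}+\eta^{k-3}(\lambda R_k-R_{k-1})-\lambda\eta^{k-5}R_{k-2}.$$ ∎

For $\varepsilon\ne0$, define
$$U_s=\operatorname{span}\{e,\ e_1,\ u+\varepsilon Y^2e\},\qquad U_t=Y^{-1}U_s .$$
The vectors $e,e_1,Y^{-1}e,Y^{-1}e_1$ form a basis of $U_1=\operatorname{span}\{Y^{-2}e,\dots,Ye\}$. Modulo $U_1$, the two remaining spanning vectors are $v_0+\varepsilon Y^2e$ and $\eta^{-1}v_0$. Hence $U=U_s\oplus U_t$. We put
$$J=\pi_tY+\pi_sY^{-1}=Y-\pi_s(Y-Y^{-1}),\qquad\sigma=YJ,\qquad\tau=JY .$$

**Lemma 2.3.2.** *The map $J$ is an involution exchanging $U_s$ and $U_t$. The maps $\sigma,\tau$ satisfy (B1) and (B3), and $\sigma e=\lambda e$. The entries of $J$ are Laurent polynomials in $\varepsilon$, and*
$$J=-\varepsilon^{-1}u\otimes\psi+O(1)\qquad(\varepsilon\to0).$$
*The eigenvalues of $\sigma$ on $U_s$ are $\lambda$, $\mu$ and $c/\mu$, where*
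$$\mu+c/\mu=\kappa-\varepsilon^{-1}\tag{5}$$
*for constants $c\ne0$ and $\kappa$ independent of $\varepsilon$.*

*Proof.* If $v\in U_s$, then $Jv=\pi_tYv\in U_t$. Moreover $Y^{-1}Jv=v-Y^{-1}\pi_sYv$ lies in $v+U_t$, so $J^2v=v$. This proves the first assertion.

The map $\sigma-1=Y\pi_t(Y-Y^{-1})$ has image in $U_s$, and $\tau=J\sigma J$. This gives (B1), and (B3) follows from Lemma 1.2.2. Since $Ye=e_1+\lambda Y^{-1}e$, we have $Je=\lambda Y^{-1}e$ and $\sigma e=\lambda e$.

The projection $\pi_s$ preserves $U_1$ and is independent of $\varepsilon$ there. From
$$u=\eta Y^{-1}(u+\varepsilon Y^2e)+Y^{-1}(Y-\eta)u-\varepsilon\eta Ye$$
we get $\pi_su=-\varepsilon\eta\,\pi_sYe$, and hence $\pi_sY^2e=\varepsilon^{-1}u+Y^2e+\eta\,\pi_sYe$. It follows that
$$\pi_s=\varepsilon^{-1}u\otimes\varphi+M_0+\varepsilon M_1,$$
where $M_0,M_1$ are constant, $M_1U\subseteq U_0$ and $M_1U_0=0$. This gives the expansion of $J$.

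Finally, $\det\sigma=-\det Y$ is constant, and
$$\operatorname{tr}\sigma=\operatorname{tr}Y^2-\operatorname{tr}\bigl(\pi_s(Y^2-1)\bigr).$$
Here $M_1(Y^2-1)$ is nilpotent and $\varphi((Y^2-1)u)=1$, so (5) follows. ∎

We now take $\mu$ as the parameter and regard $\varepsilon$ as a rational function of $\mu$ by (5). Note that $\varepsilon\to0$ both when $\mu\to\infty$ and when $\mu\to0$.

For all but countably many $\mu$, the numbers $\lambda,\mu,c/\mu$ are distinct and transcendental. We then obtain a block whose nodes are eigenvectors $e,e_\mu,e_{c/\mu}$ in $U_s$ and their images under $J$. The two types have the same eigenvalues.

Let $\Pi$ be a nonzero linear form with $\Pi\sigma=\mu\Pi$, depending rationally on $\mu$. Put $P=\Pi\pi_s$ and $Q=\Pi\pi_t$. For generic $\mu$, the value and the input of $e_\mu$ in a vector $v$ are nonzero multiples of $P(v)$ and $Q(v)$ respectively. Those of $Je_\mu$ are nonzero multiples of $P(Jv)$ and $Q(Jv)$.

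**Lemma 2.3.3.** *Let $v=\varepsilon^{-r}v^*+O(\varepsilon^{-r+1})$ be a Laurent polynomial in $\varepsilon$ with coefficients in $U$. If $P(v)=0$ identically in $\mu$, then $\varphi(v^*)=\varphi(Yv^*)=0$. If $Q(v)=0$ identically in $\mu$, then $\varphi(v^*)=\varphi(Y^{-1}v^*)=0$.*

*Proof.* We have $\Pi J=\mu^{-1}\Pi Y$ and $\pi_s(Y-Y^{-1})=Y-J$. Therefore
$$P\circ(Y-Y^{-1})=(1-\mu^{-1})\Pi Y,\qquad Q\circ(Y-Y^{-1})=\Pi(\mu^{-1}Y-Y^{-1}).$$
All the limits below are taken up to scalar factors.

As $\mu\to\infty$, the operator $\varepsilon\sigma$ tends to $-Yu\otimes\psi$, which has a simple nonzero eigenvalue by Lemma 2.3.1 (iii). Hence $\Pi\to\psi$, and so $P\to\varphi Y$ and $Q\to\varphi Y^{-1}$.

As $\mu\to0$, the same argument applied to $\sigma^{-1}=JY^{-1}$ gives $\Pi\to\psi Y^{-1}$. Hence both $P$ and $Q$ tend to $\varphi$. The lemma follows by taking both limits. ∎

### 2.4 Proof of Proposition 2.1.2 for $m\ge5$

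We extend the notation $[f]=(Y^2-1)^{-1}f(Y)e$ to Laurent polynomials in $Y$. The vectors $[f]$ do not depend on $\varepsilon$. Since $\tau[1]=[1]$, we have $J[1]=[Y]$.

Let $\nu=0$ if the chosen type is $s$, and $\nu=1$ if it is $t$. By (3), it suffices to show that neither $P$ nor $Q$ vanishes identically in $\mu$ on the vector $J^\nu a\xi_0-[wY^\nu]$. A generic $\mu$ then gives the required block, with $e'=J^\nu e_\mu$.

Suppose that one of them does vanish. Let $K=\langle\tau\rangle$ if it is $P$, and $K=\langle\sigma\rangle$ if it is $Q$. Note that $P\tau=P$ and $Q\sigma=Q$.

We work in the group $G_m\rtimes\langle J\rangle$, where the involution $J$ exchanges $\sigma$ and $\tau$. This group acts on $U$, it is generated by $Y=\sigma J$ and $J$, and $Y^m$ is central in it. Choose
$$\gamma=Y^{k_r}J\cdots Y^{k_1}JY^{k_0}\sigma^j\in KJ^\nu aH$$
with $r$ minimal. Our linear form vanishes on $v=\gamma\xi_0-[wY^\nu]$, and $r+\sum k_i$ has the same parity as $\nu$.

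If $r\ge1$, minimality has the following consequences.

- (a) We have $k_i\not\equiv0$ for $0<i<r$.
- (b) We have $k_0\not\equiv0,-1$, because $J=Y^{-1}\sigma$ and $JY^{-1}=\sigma^{-1}$. By (1), it follows that $k_0\not\equiv1,2$ if $p_j=0$, and that $k_0\not\equiv-2,-3$ if $p_j=w$.
- (c) In the case of $P$, we have $k_r\not\equiv0,-1$, because $J=\tau Y^{-1}$ and $Y^{-1}J=\tau^{-1}$. In the case of $Q$, we have $k_r\not\equiv0,1$, because $J=\sigma^{-1}Y$ and $YJ=\sigma$.

*Step 1: the vector $v$ is independent of $\varepsilon$.* Suppose that $r\ge1$. We have
$$\psi(Y^{k_0}\xi_j)=p_j\eta^{k_0-1}R_{k_0+1}+(w-p_j)\eta^{k_0-3}R_{k_0-1}.$$
By (b) and Lemma 2.3.1 (i), this is nonzero, except when $m=5$, $k_0\equiv2$ and $p_j\ne0,w$.

When it is nonzero, (a) and Lemmas 2.3.1 (iii) and 2.3.2 show that $v$ has a pole of order $r$ at $\varepsilon=0$, with leading coefficient a nonzero multiple of $Y^{k_r}u$. By Lemmas 2.3.3 and 2.3.1 (ii), this contradicts (c).

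In the exceptional case we may take $k_0=2$. Then $Y^2\xi_j=(w-p_j)[Y^2]+p_jY^5[Y^{-1}]$. Using (2) and the identities in (b), we find that $JY^2\xi_j=[f]$, where
$$f=(w-p_j)\bigl(-\lambda Y^{-1}+(\lambda+1)Y\bigr)+p_j\bigl((1+\lambda^{-1})Y^5-\lambda^{-1}Y^7\bigr).\tag{6}$$
The four coefficients are nonzero, and the four exponents represent all residues modulo $5$ except $3$. Hence $\psi(Y^k[f])=\varphi(Y^{k-1}f(Y)e)$ is nonzero for all $k\not\equiv0$. If $r\ge2$, then $v$ has a pole of order $r-1$, and we reach the same contradiction as before.

Two possibilities remain: $r=0$, or the exceptional case with $r=1$. In both, we have $v=[Y^kf-wY^\nu]$ with $k=k_r$, where $f=w-p_j+p_jY^2$ if $r=0$, and $f$ is given by (6) otherwise.

All exponents in $Y^kf-wY^\nu$ have the parity of $\nu$, and the coefficients sum to zero. This Laurent polynomial is therefore divisible by $Y^2-1$, and $v=\sum_nv_nY^ne$ with $v_n\in\Bbbk$. Since $\eta$ is transcendental over $\Bbbk$, Lemmas 2.3.3 and 2.3.1 (i) give
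$$v_n\ne0\ \Longrightarrow\ \begin{cases}n\equiv-2,-1\text{ or }0&\text{in the case of }P,\\ n\equiv-1,0\text{ or }1&\text{in the case of }Q.\end{cases}\tag{7}$$

*Step 2: the exceptional case does not occur.* Dividing by $Y^2-1$, we find that $v_{k+1}$ and $v_{k+3}$ lie in $\{p_j,\ p_j-w\}$. We also find that $v_{k-1}=\lambda(w-p_j)$ if $k-1<\nu$, and that $v_{k+5}=-p_j/\lambda$ if $k+5\ge\nu$. Hence $v_n$, $v_{n+2}$ and $v_{n+4}$ are all nonzero for some $n$. These three indices do not lie in three consecutive residue classes modulo $5$, which contradicts (7).

*Step 3: the case $r=0$.* Now $\gamma=Y^k\sigma^j$, and
$$\sum_nv_nY^n=\begin{cases}p_jY^k+w(Y^\nu+Y^{\nu+2}+\dots+Y^{k-2})&\text{if }k\ge\nu,\\ (p_j-w)Y^k-w(Y^{k+2}+Y^{k+4}+\dots+Y^{\nu-2})&\text{if }k<\nu.\end{cases}$$
If the coefficient of $Y^k$ vanishes, (1) allows us to replace $(k,j)$ by $(k-2,j+1)$ in the first case and by $(k+2,j-1)$ in the second. We may thus assume that either all $v_n$ vanish and $k\in\{-1,0\}$, or the support is the whole progression $\{\nu,\nu+2,\dots,k\}$ or $\{k,k+2,\dots,\nu-2\}$.

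Since $m\ge5$, condition (7) excludes the integers $-4,-3,1,2$ in the case of $P$, and the integers $-3,-2,2,3$ in the case of $Q$. Hence $k\in\{-2,-1,0\}$ in the first case and $k\in\{-1,0,1\}$ in the second. As
$$Y^{-2}=\tau^{-1}\sigma^{-1},\qquad Y^{-1}=J\sigma^{-1},\qquad Y=\sigma J,$$
we obtain $\gamma\in KJ^\nu\langle\sigma\rangle$. Therefore
$$a\in J^\nu KJ^\nu\langle\sigma\rangle H\subseteq\langle\tau\rangle\langle\sigma\rangle H,$$
contrary to Lemma 2.1.3. This completes the proof. ∎

## 3. Representations of 3-free Artin groups

In §3, we cut a minimal word into dihedral pieces and then build a network that carries a nonzero signal through all of them.

### 3.1 Factorizing minimal words

**Lemma 3.1.1.** *Let $a_1$ be the first letter of a minimal word for $g\in A(X)$, let $s_1$ be its type, and put $b_1=\{s_1\}$. Then $g$ has a minimal word*
$$h_Na_N\cdots h_2a_2h_1a_1,$$
*where the subwords $h_i$ may be empty, and there are types $s_2,\dots,s_N$ and bonds $b_{i+1}=\{s_i,u_{i+1}\}$, such that $h_N$ has no letter of type $s_N$ and the following hold for $1\le i<N$.*

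(i) *We have $s_{i+1}\in b_{i+1}$ and $u_{i+1}\notin b_i$.*

(ii) *No letter of $h_i$ has type in $b_i\cup\{u_{i+1}\}$.*

(iii) *Either $a_{i+1}$ is a single letter of type $u_{i+1}=s_{i+1}$, or else $a_{i+1}$ is an admissible word in $\sigma=\sigma_{s_i}$, $\tau=\sigma_{u_{i+1}}$ and no type adjacent to $s_i$ occurs twice in $h_i$.*

*Proof.* Suppose that $a_i\cdots h_1a_1$ has been constructed as the beginning of a minimal word for $g$, and write $g=g'a_i\cdots h_1a_1$. We maintain two further conditions, both of which hold for $i=1$.

- (α) No minimal word for $g'$ has first letter of type $s_i$.
- (β) Some minimal word for $g'$ either has no letter of type $s_i$, or has the property that its earliest letter with type in $b_i$ has type $s_i$.

If some minimal word for $g'$ has no letter of type $s_i$, we take it as $h_i$ and stop.

Otherwise, among the minimal words with the second property in (β), choose one in which the letter of type $s_i$ comes as early as possible. Let $x_1,\dots,x_k$ be the letters before it; none has type in $b_i$. We have $k\ge1$ by (α). The type of $x_k$ is adjacent to $s_i$, since otherwise we could exchange $x_k$ with the next letter.

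*Case 1: some type $u$ adjacent to $s_i$ occurs twice among $x_1,\dots,x_k$.* Let $x_l$ be the earliest letter of type $u$. Put $h_i=x_{l-1}\cdots x_1$, $a_{i+1}=x_l$ and $s_{i+1}=u_{i+1}=u$. The new remainder satisfies (α), because two consecutive letters of type $u$ could be merged. It satisfies (β), because the second letter of type $u$ comes before any letter of type $s_i$.

*Case 2: there is no such type.* Let $u_{i+1}$ be the type of $x_k$, and put $h_i=x_{k-1}\cdots x_1$. Consider the minimal words for $g'$ that begin with $h_i$ and continue with a word $a_{i+1}$ in the types $s_i$ and $u_{i+1}$. Choose one in which $a_{i+1}$ has as many letters as possible.

Then $a_{i+1}$ has at least two letters and is minimal in the dihedral Artin group. No minimal word for it there begins with type $s_i$, since that type would then occur earlier than in the word chosen above. Thus $a_{i+1}$ is admissible.

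By maximality, no minimal word for the new remainder has its first letter of a type in $b_{i+1}$. Fix one such word, and let $s_{i+1}$ be whichever element of $b_{i+1}$ occurs earliest in it, or either element if neither occurs. Then (α) and (β) hold.

In both cases (i)–(iii) hold and the remainder becomes shorter, so the process ends. ∎

### 3.2 Main results

**Theorem 3.2.1.** *Let $X$ be 3-free, let $I\subseteq S$, and let $g\in A(X)\setminus A_I$. Then there is a finite dimensional $\widetilde{TL}(X)$-module with a vector $\xi$ that is fixed by $A_I$ but not by $g$.*

*Proof.* We may replace $g$ by an element of $gA_I$ with the shortest possible minimal word. The type $s_1$ of its first letter then lies outside $I$. Factorize $g$ as in Lemma 3.1.1, and let $L$ be the number of letters. We construct a network whose distinguished node has type $s_1$, so that $A_I$ fixes $\xi$.

*Step 1: a chain of blocks.* We define nodes $z_i$ of type $s_i$, together with nonzero numbers $p_i$ and $w_i$. Give $z_1$ any transcendental eigenvalue. If $a_1=\sigma_{s_1}^k$, put $p_1=(k)$ and $w_1=1$.

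Given $z_i$, $p_i$ and $w_i$, we attach at $z_i$ a block $B_{i+1}$ for the bond $b_{i+1}$. All of its other nodes are new.

- If $a_{i+1}$ is a single letter with exponent $k$, we use a Chebyshev block with $j=1$, taking the one for $m=4$ if the label is infinite. Its second node is $z_{i+1}$, and we put $w_{i+1}=\beta cp_i$ and $p_{i+1}=(k)w_{i+1}$.
- Otherwise we apply Proposition 2.1.2 with $a=a_{i+1}$, $e=z_i$, $p=p_i$, $w=w_i$ and chosen type $s_{i+1}$. We put $z_{i+1}=e'$, and we let $p_{i+1}$ and $w_{i+1}$ be its value and its input.

Since $b_{i+1}\ne b_i$, no node lies in two blocks for the same bond.

*Step 2: completing the network.* We perform the following operation $L$ times. For each existing node, and each bond at its type for which it does not yet lie in a block, attach a new block at that node. Use a trivial block if the label is even or infinite. If the label is odd, use a double block with the node as its root; this is possible because the label is at least $5$.

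Next, add unattached nodes so that, for each eigenvalue, the number of nodes with that eigenvalue is the same for all types. For an odd bond, every block used so far contains each eigenvalue equally often in its two types. We can therefore pair off the remaining nodes into Chebyshev blocks. For the other bonds we use trivial blocks. The result is a network, and Proposition 1.3.2 gives a module $V$.

Apply the letters of $g$ to $\xi$ one at a time. A node created in round $k$ cannot acquire a nonzero value during the first $k$ letters. The blocks added after the $L$ rounds contain only nodes of round $L$ and unattached nodes, so they have no effect on the calculation.

We may thus ignore them and regard the blocks as forming a tree, each block being attached at a single node. If $B$ is attached at $z$, the *branch* of $B$ consists of the nodes of $B$ other than $z$, together with all nodes subsequently attached beyond them. The only inputs that enter this branch from outside go from $z$ to the nodes of $B$ of the opposite type. Therefore:

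(†) *If $z$ has type $s$ and $B$ belongs to the bond $\{s,t\}$, then a branch on which all values are zero remains zero under any letter whose type is not $t$.*

*Step 3: following the signal.* We claim that after $a_i\cdots h_1a_1$ has been applied to $\xi$,

- the node $z_i$ has value $p_i$;
- its input from $B_i$ (or from $\xi$, if $i=1$) is $w_i$;
- all the branches attached at $z_i$ are zero.

This is clear for $i=1$. Assume it for $i$, and write $u=u_{i+1}$.

By Lemma 3.1.1 (ii), the word $h_i$ changes neither the value of $z_i$ nor its input from $B_i$, and by (†) it leaves the branch of $B_{i+1}$ zero. If $a_{i+1}$ is a single letter, the claim for $i+1$ follows at once from Step 1 and (†).

Suppose that $a_{i+1}$ is admissible. We examine the inputs that the nodes of $B_{i+1}$ receive from outside $B_{i+1}$ while $a_{i+1}$ is applied. Only letters of types $s_i$ and $u$ occur during this time.

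First, the input to $z_i$ from $B_i$ (or from $\xi$) stays equal to $w_i$, because $u\notin b_i$.

Secondly, any other nontrivial block attached at $z_i$ is a double block for a bond $\{s_i,t\}$ with $t\ne u$. The type $t$ occurs at most once in $h_i$, and the branch is zero until it does. By Example 1.2.3 (iii), this block gives input zero to $z_i$ throughout $a_{i+1}$.

Thirdly, a block attached at any other node of $B_{i+1}$ belongs to a bond whose other end lies outside $\{s_i,u\}$. By (†), its branch remains zero.

The values on $B_{i+1}$ therefore evolve exactly by the affine action of Proposition 2.1.2, starting from $p_ie$ with $w=w_i$. This proves the claim for $i+1$.

Finally, $h_N$ has no letter of type $s_N$. The coefficient of $z_N$ in $g\xi$ is thus $p_N\ne0$, and $g\xi\ne\xi$. ∎

### 3.3 Applications

Recall that a subgroup is *separable* if it is an intersection of subgroups of finite index.

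**Corollary 3.3.1.** *Let $X$ be 3-free. Then $A(X)$ embeds in the unit group of $\widetilde{TL}(X)$, and every conjugate of a subgroup $A_I$ is separable in $A(X)$. In particular, $A(X)$ is residually finite.*

*Proof.* The first assertion is Theorem 3.2.1 with $I=\emptyset$.

For the second, we follow Malcev [17]. Let $g\notin A_I$, and take $V$ and $\xi$ as in the theorem. The matrix entries of the generators and their inverses generate a finitely generated subring $R$ of $\mathbb C$, and $g\xi-\xi$ has a nonzero coordinate $d\in R$. The quotient of $R[d^{-1}]$ by a maximal ideal is a finite field. Over this field, the stabilizer of $\xi$ is a subgroup of finite index that contains $A_I$ but not $g$. Separability passes to conjugates, and residual finiteness is the case $I=\emptyset$. ∎

An Artin group is called *even* if all its finite labels are even. Such a group is 3-free, and finitely generated residually finite groups are Hopfian [17].

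**Corollary 3.3.2.** *Every finitely generated even Artin group is residually finite and Hopfian, and its parabolic subgroups are separable.* ∎

**Remark 3.3.3.** The hypothesis on the labels is essential to our method. Neither family of blocks in §2 exists for $m=3$. In type $A_n$, the Chebyshev blocks assemble to give the Burau representation, which is not faithful for $n\ge4$ [2].

If every node of a network has the same eigenvalue $-q$, the quadratic relations hold and the network gives a module for $TL(X)$. Our proof needs many different eigenvalues, and it leaves the following statement open.

**Conjecture 3.3.4.** *If $X$ is 3-free, the homomorphism from $A(X)$ to the unit group of $TL(X)$, with generic parameter, is injective.*
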